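# The sharp Fiala–Huber inequality and bi-Lipschitz parametrization for Q-curvature in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g=e^{2u}|dx|^2$ be a normal conformal metric on $\mathbb R^n$, and let $\alpha<1$ and $\beta<\infty$ be the normalized integrals of the positive and negative parts of its $Q$-curvature. We prove the sharp isoperimetric inequality for $g$ with no sign condition on $Q$: the constant is $1-\alpha$ times the Euclidean one, independently of $\beta$. We also prove that $(\mathbb R^n,g)$ is bi-Lipschitz to Euclidean space, with an explicit constant that depends only on $\alpha$ and $\beta$, and we find the best constant when $Q\ge0$. Finally, we solve the quasiconformal Jacobian problem for logarithmic potentials of arbitrary finite signed measures.

## 1. Introduction

Let $\mu=\mu^+-\mu^-$ be a finite signed Borel measure on $\mathbb R^n$. Put
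$$\alpha=\mu^+(\mathbb R^n),\qquad \beta=\mu^-(\mathbb R^n),\qquad M=\alpha+\beta,$$
and
$$u(x)=C_0+\int \log\frac{1+|y|}{|x-y|}\,d\mu(y),\qquad g=e^{2u}|dx|^2. \tag{1}$$
We call $g$ a *smooth normal metric* if $u$ is smooth and $\mu$ has a locally bounded density. In that case $\mu=c_n^{-1}Q_g\,dv_g$, where $(-\Delta)^{n/2}u=2Q_ge^{nu}$ and $c_n=(n-1)!\,|S^n|/4$. For $n=2$, $\mu$ is the Gauss curvature measure divided by $2\pi$. We write
$$V_g(\Omega)=\int_\Omega e^{nu}\,dx,\qquad P_g(\Omega)=\int_{\partial\Omega}e^{(n-1)u}\,d\mathcal H^{n-1},$$
and $\omega_n$ for the volume of the Euclidean unit ball.

Two sharp theorems describe surfaces with $\alpha<1$. Fiala and Huber [Fi, Hu] proved that $P_g(\Omega)^2\ge4\pi(1-\alpha)V_g(\Omega)$. Bonk and Lang [BL] proved that the surface is bi-Lipschitz to the plane with constant $\sqrt{(1+\beta)/(1-\alpha)}$. The question is whether the integral of $Q$ has the same power in higher dimensions. Its isoperimetric part goes back to A. Chang (see [LX]).

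### Previous results

- Chang, Qing and Yang [CQY] identified $1-\mu(\mathbb R^n)$ with the normalized isoperimetric ratio of very large balls.
- Bonk, Heinonen and Saksman [BHS] showed that $e^{nu}$ is comparable to a quasiconformal Jacobian when $M$ is below a very small dimensional constant. This gives a bi-Lipschitz parametrization.
- Y. Wang [W1] obtained a bi-Lipschitz parametrization for continuous densities with $\mu(\mathbb R^n)<1$, with a constant depending on the particular metric. She also treated a single atom plus a small measure.
- Wang [W2] proved an isoperimetric inequality for $\alpha<1$, with an inexplicit constant $C(n,\alpha,\beta)$, using strong $A_\infty$ weights.
- Li and Xu [LX] showed that a sign on $Q$ forces the same sign on the sectional curvature. They deduced the sharp isoperimetric inequality for $Q\ge0$ from Brendle's theorem [Br]. They reduced the case $Q\le0$ to the Cartan–Hadamard conjecture, a proof of which has since been announced [OA].
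- Chen, Gui and Zhang [CGZ] proved sharp Huber-type inequalities on the unit ball.

To our knowledge, when $n\ge3$ and $Q$ changes sign, it was not known even that the isoperimetric constant can be taken independent of $\beta$. Nor was a bi-Lipschitz bound in terms of $n,\alpha,\beta$ known in the full range $\alpha<1$.

### New results

**Theorem A.** *Let $n\ge3$ and $\alpha<1$. Every bounded open set $\Omega\subset\mathbb R^n$ with smooth boundary satisfies*
$$P_g(\Omega)^{\frac n{n-1}}\ \ge\ n^{\frac n{n-1}}\omega_n^{\frac1{n-1}}\,(1-\alpha)\,V_g(\Omega). \tag{2}$$
*For every prescribed pair $(\alpha,\beta)$ the constant is best possible, even among smooth normal metrics. For a smooth normal metric and $\Omega\neq\emptyset$, equality holds if and only if $\mu=0$ and $\Omega$ is a ball.*

**Theorem B.** *Let $n\ge2$ and $\alpha<1$. There is a quasiconformal homeomorphism $f$ of $\mathbb R^n$ such that*
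$$L^{-1}e^{u(x)}|v|\le |Df(x)v|\le L\,e^{u(x)}|v|\qquad\text{for a.e. }x\text{ and all }v, \tag{3}$$
*where*
$$L=\exp\frac{M(1+M)^5}{(1-\alpha)^2}.$$
*If $\mu\ge0$, one can take $L=(1-\alpha)^{-1/2}$, and this is best possible.*

When $u$ is continuous, (3) says that $f:(\mathbb R^n,g)\to\mathbb R^n$ is $L$-bi-Lipschitz. The constant does not depend on $n$. The threshold $\alpha<1$ is optimal, by the next theorem.

**Theorem C.** *For $n\ge2$ and any finite signed measure $\mu$, the following are equivalent.*

*(a) $\mu(\{y\})<1$ for every $y\in\mathbb R^n$, and $\mu(\mathbb R^n)<1$.*

*(b) There are a quasiconformal homeomorphism $f$ of $\mathbb R^n$ and a constant $C$ with $C^{-1}e^{nu}\le\det Df\le Ce^{nu}$ a.e.*

*(c) $e^{nu}$ is an $A_\infty$ weight.*

We do not know whether the exact Bonk–Lang constant holds for signed $\mu$ when $n\ge3$.

### Methods

Theorem A rests on the observation that $e^uH_g=H+\partial_\nu u$ is affine in $\mu$. When it is paired in $L^2$ with the Euclidean mean curvature $H$, a unit point mass subtracts an amount between $0$ and $\|H\|_2^2$. So $\mu^-$ can be discarded, and $\mu^+$ costs at most the factor $1-\alpha$. The sharp $L^2$ Michael–Simon inequality of Case and Mengesha [CM] then gives a sharp Willmore-type inequality for $g$. A variant of Kleiner's argument [Kl] converts it into (2).

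For Theorems B and C we use a flow, as in [BHS], but we keep $\mu$ fixed and flow in the smoothing scale of its potential. The distortion is then a quadratic expression, which we control by an energy estimate along each trajectory.

## 2. Approximation

For $t\ge0$ put
$$K_t(x,y)=\log\frac{1+|y|}{\sqrt{|x-y|^2+t^2}},\qquad u_t(x)=C_0+\int K_t(x,y)\,d\mu(y).$$
Thus $u_0=u$, and $u_t(x)$ is smooth in $(x,t)$ for $t>0$. Let $\mu_j$ be the mollification at scale $1/j$ of the restriction of $\mu$ to $B(0,j)$. It has a smooth compactly supported density, and $\mu_j^+(\mathbb R^n)\le\alpha$.

**Lemma 1.** *Suppose that $\mu(\{y\})<1$ for all $y$. Let $\lambda$ be Lebesgue measure on a ball, with $d=n$, or area measure on a compact smooth hypersurface, with $d=n-1$. Let $v_j$ be either $u_{1/j}$ or the potential (1) of $\mu_j$. Then $e^{v_j}\to e^u$ in $L^d(\lambda)$.*

*Proof.* Since $\lambda(B(x,r))\le Cr^d$, the map $y\mapsto K_0(\cdot,y)$ is bounded and continuous into $L^1(\lambda)$. Also $-C\le K_t\le K_0$ for $x\in\operatorname{supp}\lambda$ and $t\le1$. In both cases dominated convergence gives $v_j\to u$ in $L^1(\lambda)$.

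By Vitali's theorem, it suffices to bound $e^{v_j}$ in $L^p(\lambda)$, for some $p>d$, near each point $x_0$. Choose $r>0$ and $a\in(0,1)$ with $\mu^+(B(x_0,3r))<a$. For $x\in B(x_0,r)$ and large $j$,
$$v_j(x)\le C+a\int\log^+\frac1{|x-y|}\,d\nu_j(y)$$
for some probability measure $\nu_j$. If $d<p<d/a$, Jensen's inequality gives
$$\int_{B(x_0,r)}e^{pv_j}\,d\lambda\le C\sup_y\int\max\{1,|x-y|^{-pa}\}\,d\lambda(x)<\infty.\qquad\square$$

## 3. A sharp Willmore-type inequality

In Sections 3 and 4, $m=n-1\ge2$ and $\sigma=|S^m|=n\omega_n$. Mean curvature is normalized so that the unit sphere has $H=1$.

The next result is due to Case and Mengesha [CM]. For completeness we include a proof, which, like theirs, uses the argument of Frank and Lieb [FL].

**Lemma 2.** *Let $m\ge3$, $c=m(m-2)/4$ and $q=2m/(m-2)$. Every closed smooth submanifold $\Gamma^m\subset\mathbb R^N$ and every Lipschitz function $f$ on it satisfy*
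$$\mathcal E(f):=\int_\Gamma\big(|\nabla f|^2+c|H|^2f^2\big)\ \ge\ c\,\sigma^{2/m}\|f\|_q^2 .$$

*Proof.* Since $q>2$, we may assume that $\Gamma$ is connected. The Gauss equation gives
$$c|H|^2=\frac{m-2}{4(m-1)}\big(R_\Gamma+|\mathring{\mathrm{II}}|^2\big),$$
where $\mathring{\mathrm{II}}$ is the trace-free second fundamental form. Hence $\Lambda=\inf\mathcal E(f)/\|f\|_q^2$ is invariant under conformal maps of the ambient space. We may therefore regard $\Gamma$ as a submanifold of $S^N$, with mean curvature $H_S$, where
$$\mathcal E(f)=\int_\Gamma\big(|\nabla f|^2+c(1+|H_S|^2)f^2\big).$$

Suppose that $\Lambda<c\sigma^{2/m}$. By Aubin's existence theorem [Au], an infimum below this threshold is attained by a smooth $f>0$, which we normalize by $\|f\|_q=1$. By Hersch's balancing lemma, after a Möbius transformation we have $\int f^q\xi_i=0$ for all coordinate functions $\xi_i$ of $S^N\subset\mathbb R^{N+1}$.

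The second variation gives $\mathcal E(f\xi_i)\ge(q-1)\Lambda\int f^q\xi_i^2$. Summing over $i$,
$$\mathcal E(f)+m\int f^2\ge(q-1)\,\mathcal E(f),$$
that is, $\mathcal E(f)\le c\int f^2$. So $f$ is constant, $H_S=0$, and $\Lambda=c|\Gamma|^{2/m}$. But a closed minimal submanifold of the sphere has volume at least $\sigma$, by the monotonicity formula for its cone. This is a contradiction. $\square$

Call a nonempty bounded open set $E\subset\mathbb R^n$ *admissible* if $\partial E$ is a disjoint union $\Sigma\cup S$, where:

- $S$ is compact and $\mathcal H^{m-2}(S)=0$ (so $S=\emptyset$ if $m=2$);
- $\Sigma$ is a smooth hypersurface of bounded mean curvature, with $E$ locally on one side;
- $\mathcal H^m(\Sigma\cap B(x,r))\le Cr^m$ for all $x$ and $r$.

Let $\nu$ be the outer unit normal and $H=\frac1m\operatorname{div}_\Sigma\nu$. Norms and inner products on $\Sigma$ refer to Euclidean area.

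**Lemma 3.** *If $E$ is admissible, then for every smooth vector field $Z$ on $\mathbb R^n$,*
$$\int_\Sigma\operatorname{div}_\Sigma Z=m\int_\Sigma H\,Z\cdot\nu. \tag{4}$$
*Moreover,*
$$\|H\|_2\ge\sigma^{1/m}|\Sigma|^{\frac12-\frac1m}. \tag{5}$$

*Proof.* If $m=2$, then $\Sigma$ is closed, (4) is the divergence theorem, and (5) is Willmore's inequality $\int H^2\ge4\pi$.

Let $m\ge3$. Cover $S$ by finitely many balls $B(x_i,r_i)$, centered on $S$, with $\sum r_i^{m-2}<1/j$. Put
$$\chi_j=\min_i\min\{1,(|x-x_i|/r_i-1)^+\},$$
and $\chi_j=1$ if $S=\emptyset$. Then $\chi_j$ has compact support in $\Sigma$, $\chi_j\to1$ on $\Sigma$, and $\int_\Sigma|\nabla\chi_j|^2\le C/j$. Applying the divergence theorem to $\chi_jZ$ and letting $j\to\infty$ gives (4).

Choose $\psi\in C^\infty(\Sigma)$ that equals $1$ near $\operatorname{supp}\chi_j$, equals $-1$ outside a compact set, and has $0$ as a regular value. Then
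$$\Gamma=\{(x,z)\in\Sigma\times\mathbb R:\ z^2=\psi(x)\}$$
is a closed smooth submanifold of $\mathbb R^{n+1}$. At height $z=1$ it contains a copy of a neighborhood of $\operatorname{supp}\chi_j$. Apply Lemma 2 to $\chi_j$ on this copy, extended by zero, and let $j\to\infty$. This gives (5). $\square$

The mean curvature of $\Sigma$ in the metric $g$ is $H_g=e^{-u}(H+\partial_\nu u)$, and its area element is $dA_g=e^{mu}d\mathcal H^m$.

**Proposition 4.** *Let $g$ be a smooth normal metric with $\alpha<1$, and let $E$ be admissible. Then*
$$\int_\Sigma|H_g|^m\,dA_g\ \ge\ (1-\alpha)^m\sigma .$$
*The inequality is strict if $\mu\ne0$.*

*Proof.* For $y\in\mathbb R^n$ and $x\in\Sigma\setminus\{y\}$ put
$$k_y(x)=\frac{(x-y)\cdot\nu(x)}{|x-y|^2},\qquad\text{so that}\qquad \partial_\nu u=-\int k_y\,d\mu(y).$$
The area growth bound gives $\sup_y\int_\Sigma|x-y|^{-1}d\mathcal H^m(x)<\infty$. This justifies dominated convergence and Fubini's theorem below.

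Take $Z=(x-y)/(|x-y|^2+t^2)$ with $t>0$, and let $Z^\top$ be its tangential part. Since $m\ge2$,
$$\operatorname{div}_\Sigma Z=\frac m{|x-y|^2+t^2}-2|Z^\top|^2\ \ge\ m|Z|^2-2|Z^\top|^2\ \ge\ m(Z\cdot\nu)^2.$$
Insert this in (4) and let $t\to0$. Fatou's lemma gives $\|k_y\|_2^2\le\langle H,k_y\rangle$. Expanding $\|H-k_y\|_2^2$, we obtain the two-sided estimate
$$\|k_y\|_2^2\ \le\ \langle H,k_y\rangle\ \le\ \|H\|_2^2-\|H-k_y\|_2^2. \tag{6}$$
In particular $0\le\langle H,k_y\rangle\le\|H\|_2^2$ for every $y$. Therefore
$$\begin{aligned}\langle H,H+\partial_\nu u\rangle&=\|H\|_2^2-\int\langle H,k_y\rangle\,d\mu^+(y)+\int\langle H,k_y\rangle\,d\mu^-(y)\\&\ge(1-\alpha)\|H\|_2^2 .\end{aligned} \tag{7}$$
By Cauchy–Schwarz, $\|H+\partial_\nu u\|_2\ge(1-\alpha)\|H\|_2$. Hölder's inequality and (5) now give
$$\Big(\int_\Sigma|H_g|^m\,dA_g\Big)^{1/m}=\|H+\partial_\nu u\|_m\ge|\Sigma|^{\frac1m-\frac12}\|H+\partial_\nu u\|_2\ge(1-\alpha)\sigma^{1/m}.$$

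For strictness, fix $x\in\Sigma$. If $y\ne x$ and $\langle H,k_y\rangle$ equals $0$ or $\|H\|_2^2$, then (6) and continuity force $k_y(x)=0$ or $k_y(x)=H(x)$. Each of these equations confines $y$ to a hyperplane or a sphere. Hence $0<\langle H,k_y\rangle<\|H\|_2^2$ for Lebesgue-almost every $y$. Since $\mu$ is absolutely continuous, (7) is strict unless $\mu=0$. $\square$

## 4. Proof of Theorem A

Put $c_*=n\omega_n^{1/n}(1-\alpha)^{m/n}$. Then (2) reads $P_g\ge c_*V_g^{m/n}$, and
$$c_*^n/n^m=(1-\alpha)^m\sigma. \tag{8}$$
By Lemma 1, it suffices to prove (2) when $\mu$ has a smooth compactly supported density. Suppose, in this case, that
$$P_g(\Omega)-c_*V_g(\Omega)^{m/n}=-\varepsilon<0.$$

**Step 1: a confined minimizer.** As $|x|\to\infty$, we have $x\cdot\nabla u\to\beta-\alpha>-1$. Choose $R$ such that $\Omega\subset B_R$ and
$$1+x\cdot\nabla u>0\qquad\text{for }|x|\ge R. \tag{9}$$
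Let $v_0=(\varepsilon/c_*)^{n/m}$. Choose a smooth, radial, radially nondecreasing function $W$ with $W=0$ on $B_R$ and $W\ge c_*v_0^{-1/n}+1$ outside $B_{R+1}$. Consider
$$\mathcal F(E)=P_g(E)+\int_EW\,dv_g-c_*V_g(E)^{m/n}$$
on sets $E\subset B_{R+2}$ of finite perimeter, with $P_g$ computed on the reduced boundary. A minimizer $E$ exists by BV compactness and lower semicontinuity. Put $V=V_g(E)$. Since $\mathcal F(E)\le-\varepsilon$,
$$V\ge v_0,\qquad P_g(E)<c_*V^{m/n}. \tag{10}$$

By (9), the field $e^{mu}x/|x|$ has positive divergence for $|x|\ge R$. Integrating its divergence over $E\setminus B_r$ gives $P_g(E\cap B_r)\le P_g(E)$ for a.e. $r>R$. We also have
$$V^{m/n}-V_1^{m/n}\le V^{-1/n}(V-V_1)\qquad\text{for }0\le V_1\le V. \tag{11}$$
Hence $\mathcal F(E\cap B_r)\le\mathcal F(E)-V_g(E\setminus B_r)$ for a.e. $r>R+1$. So $E\subset B_{R+1}$ up to a null set, and the constraint $E\subset B_{R+2}$ is inactive.

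**Step 2: regularity.** Let $P$ denote Euclidean perimeter. Comparing $E$ with $E\setminus B(x,r)$ and using (11) gives $P(E;B(x,r))\le Cr^m$. The weight $e^{mu}$ is positive and locally Lipschitz. Freezing it at the center of a small ball, we obtain
$$P(E;B(x,r))\le P(F;B(x,r))+Cr^n\qquad\text{whenever }E\triangle F\Subset B(x,r).$$

The regularity theory for such almost minimizers [Ta] gives the following, after a change of $E$ by a null set. The set $E$ is open and $\partial E=\Sigma\cup S$, where $\Sigma$ is a $C^{1,\gamma}$ hypersurface. The singular set $S$ is compact, has Hausdorff dimension at most $n-8$, and is empty if $n\le7$. Blow-ups of $E$ are perimeter-minimizing cones, and a boundary point lies in $\Sigma$ if a blow-up there is a half-space.

The Euler–Lagrange equation on $\Sigma$ is
$$H_g=h-\frac Wm,\qquad h=\frac{c_*}{n}V^{-1/n}. \tag{12}$$
So $\Sigma$ is smooth by elliptic regularity, $H$ is bounded, and $E$ is admissible.

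**Step 3: $0<H_g\le h$.** The upper bound follows from $W\ge0$. Let $x_0$ be a point of $\partial E$ farthest from the origin. If $|x_0|\le R$, then $H_g\equiv h$.

Suppose that $|x_0|>R$. A blow-up at $x_0$ is a minimizing cone contained in a half-space, so it is that half-space [Gi, Theorem 15.5]. Thus $x_0\in\Sigma$, with $\nu(x_0)=x_0/|x_0|$ and $H(x_0)\ge1/|x_0|$. By (9), $H_g(x_0)>0$. On $\Sigma$ the function $W$ is largest at $x_0$, so (12) gives $H_g\ge H_g(x_0)>0$.

**Step 4: the contradiction.** By Proposition 4, Step 3, (10) and (8),
$$(1-\alpha)^m\sigma\le h^mP_g(E)<c_*^n/n^m=(1-\alpha)^m\sigma.$$
This proves (2).

**Equality.** Suppose that a smooth normal metric and a nonempty $\Omega$ give equality. Then $\Omega$ minimizes $P_g-c_*V_g^{m/n}$ among smooth bounded open sets. The first variation gives $H_g=c_*V_g(\Omega)^{-1/n}/n$ on $\partial\Omega$. By (8), equality holds in Proposition 4, so $\mu=0$. Then $u$ is constant, and $\Omega$ is a ball by the Euclidean equality case. The converse is clear.

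**Sharpness.** For $\mu=\alpha\delta_0$ and $C_0=0$,
$$P_g(B_r)=n\omega_nr^{m(1-\alpha)},\qquad V_g(B_r)=\frac{\omega_n\,r^{n(1-\alpha)}}{1-\alpha},$$
so (2) is an equality. For $\mu=\alpha\delta_0-\beta\delta_y$ with $y\ne0$, the ratio of the two sides of (2) on $B_r$ therefore tends to $1$ as $r\to0$. By Lemma 1, mollification gives smooth normal metrics with the same $\alpha$ and $\beta$ for which the ratio is arbitrarily close to $1$. $\blacksquare$

## 5. A flow through scales

From now on $n\ge2$. Call a function $w\in L^n_{\rm loc}$, positive a.e., *$L$-realizable* if there is an orientation-preserving quasiconformal homeomorphism $f$ of $\mathbb R^n$ such that all singular values of $Df$ lie in $[L^{-1}w,Lw]$ a.e.

**Lemma 5.** *If each $w_j$ is $L$-realizable, $w_j\to w$ in $L^n_{\rm loc}$, and $w>0$ a.e., then $w$ is $L$-realizable.*

*Proof.* Normalize the corresponding maps by $f_j(0)=0$. They are uniformly quasiconformal, and the volumes $|f_j(B_1)|$ are bounded above and away from zero. By quasiconformal compactness [Va], a subsequence converges locally uniformly to a quasiconformal homeomorphism $f$. It also converges weakly in $W^{1,n}_{\rm loc}$.

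By weak continuity of minors [Re], $\operatorname{adj}Df_j\rightharpoonup\operatorname{adj}Df$ in $L^{n/(n-1)}_{\rm loc}$ and $\det Df_j\to\det Df$ in distributions. The operator norm is convex and $w_j$ converges strongly in $L^n_{\rm loc}$. Hence the inequalities
$$\|Df_j\|\le Lw_j,\qquad w_j\|\operatorname{adj}Df_j\|\le L\det Df_j,\qquad \det Df_j\ge L^{-n}w_j^n$$
pass to the limit. The least singular value of $Df$ is $\det Df/\|\operatorname{adj}Df\|$, so the lemma follows. $\square$

Write
$$t=e^s,\qquad\Psi(z)=\frac z{1+|z|^2},\qquad\eta_y=\frac{x-y}t,\qquad X(x,t)=\int\Psi(\eta_y)\,d\mu(y).$$
Then $|\Psi|\le\frac12$, and $D\Psi(z)=(1+|z|^2)^{-1}I-2\Psi(z)\otimes\Psi(z)$ has norm at most $1$. Differentiating $u_t$ gives
$$t\nabla u_t=-X,\qquad \partial_su_t=-\int\frac{d\mu(y)}{1+|\eta_y|^2},\qquad t^2D^2u_t=-\int D\Psi(\eta_y)\,d\mu(y). \tag{13}$$

**Proposition 6.** *Let $0<\delta\le1$ and $\ell\ge0$. Suppose that for every $x_0\in\mathbb R^n$ the set*
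$$\{s\in\mathbb R:\ \mu(\overline B(x_0,e^s))>1-\delta\} \tag{14}$$
*has Lebesgue measure at most $\ell$. Put*
$$A=1+\frac M4,\qquad N=A\Big(1+\frac M\delta\Big)+\sqrt{\frac{M\ell}\delta},\qquad L=\exp\Big(\frac12M(M+2)N^2\Big).$$
*Then $e^{u_\varepsilon}$ is $L$-realizable for every $\varepsilon>0$.*

*Proof.* For $t\ge\varepsilon$, let $\phi_t$ be the flow of
$$\frac{dx}{dt}=X(x,t),\qquad \phi_\varepsilon=\mathrm{id}.$$
Since $|X|\le M/2$ and $\|D_xX\|\le M/t$, each $\phi_t$ is an orientation-preserving diffeomorphism of $\mathbb R^n$. Fix a trajectory $x=\phi_t(x_0)$ and a nonzero transported vector $v=D\phi_t(x_0)v_0$. Primes denote $d/ds$ along the trajectory.

**Step 1: the distortion identity.** We have $x'=tX$ and $v'=\int D\Psi(\eta_y)v\,d\mu(y)$. With $\hat v=v/|v|$, (13) gives
$$\big(u_t(x)\big)'=-\int\frac{d\mu(y)}{1+|\eta_y|^2}-|X|^2,$$
$$(\log|v|)'=\int\frac{d\mu(y)}{1+|\eta_y|^2}-2\int\big(\Psi(\eta_y)\cdot\hat v\big)^2d\mu(y).$$
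The first terms cancel, and so
$$\Big(\log\big(e^{u_t(x)}|v|\big)\Big)'=-|X|^2-2\int\big(\Psi(\eta_y)\cdot\hat v\big)^2\,d\mu(y). \tag{15}$$

**Step 2: the energy estimate.** Fix $T>\varepsilon$, and let $\|\cdot\|$ now denote the norm of $L^2([\log\varepsilon,\log T],ds)$. We claim that
$$\|\Psi(\eta_y)\|\le N\qquad\text{for every }y. \tag{16}$$
Put $\zeta=(x-x_0)/t$ and $b_y=(x_0-y)/t$, so that $\eta_y=\zeta+b_y$. Then
$$\zeta(\log\varepsilon)=0,\qquad|\zeta|\le M/2,\qquad\zeta'=-\zeta+X.$$
Define $r_y$ by
$$\Psi(\eta_y)=\mathbf 1_{\{|b_y|\le1\}}\Psi(\zeta)+r_y .$$
If $|b_y|\le1$, then $|r_y|\le|b_y|$, because $\Psi$ is $1$-Lipschitz. If $|b_y|>1$, then
$$|b_y|\,|r_y|\le(|\eta_y|+|\zeta|)\,|\Psi(\eta_y)|\le A.$$
Since $|b_y|=|x_0-y|e^{-s}$, integration gives $\|r_y\|^2\le\frac12+\frac12A^2\le A^2$.

Let $\rho=\int r_y\,d\mu(y)$. Then $\|\rho\|\le MA$ by Minkowski's inequality, and $X=\mu(\overline B(x_0,t))\Psi(\zeta)+\rho$. Hence
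$$\tfrac12\big(|\zeta|^2\big)'=-|\zeta|^2+\mu\big(\overline B(x_0,t)\big)\frac{|\zeta|^2}{1+|\zeta|^2}+\zeta\cdot\rho .$$
The middle term is at most $(1-\delta)|\zeta|^2$ off the set (14), and at most $M$ on it. Integrating,
$$0\le-\delta\|\zeta\|^2+M\ell+MA\|\zeta\|.$$
Therefore
$$\|\zeta\|\le\frac{MA}\delta+\sqrt{\frac{M\ell}\delta}. \tag{17}$$
Since $\|\Psi(\eta_y)\|\le\|\zeta\|+A$, this proves (16).

**Step 3: the limit $T\to\infty$.** By (16), $\|X\|\le MN$. The integral of (15) therefore lies in
$$\big[-(M^2+2\alpha)N^2,\ 2\beta N^2\big],$$
an interval of length $2\log L$. So there is a constant $\theta>0$, independent of $x$, $v$ and $T$, such that
$$L^{-1}e^{u_\varepsilon(x)}|v|\le\theta\,e^{u_T(\phi_T(x))}|D\phi_T(x)v|\le Le^{u_\varepsilon(x)}|v|$$
for all $x$ and $v$. The map $\theta e^{u_T(\phi_T(0))}\phi_T$ thus shows that
$$w_T(x)=\exp\big(u_\varepsilon(x)+u_T(\phi_T(0))-u_T(\phi_T(x))\big)$$
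is $L$-realizable. By (13),
$$|u_T(\phi_T(0))-u_T(\phi_T(x))|\le\frac M2\cdot\frac{|\phi_T(x)-\phi_T(0)|}T .$$
Since $|\phi_T(x)-x|\le MT/2$, the right side is bounded on compact sets, uniformly in $T\ge\varepsilon$.

It also tends to zero for each $x$. Indeed, along every trajectory $\zeta$ is square integrable on $[\log\varepsilon,\infty)$ by (17), and $|\zeta'|\le M$. So $\zeta\to0$, which means that $\phi_T(x)/T\to0$.

Hence $w_T\to e^{u_\varepsilon}$ in $L^n_{\rm loc}$, and Lemma 5 completes the proof. $\square$

## 6. Proofs of Theorems B and C

### Theorem B for signed measures

If $\alpha<1$, the hypothesis of Proposition 6 holds with $\delta=1-\alpha$ and $\ell=0$. Then
$$N=\Big(1+\frac M4\Big)\frac{1+\beta}{1-\alpha},\qquad\frac12M(M+2)N^2\le\frac{M(1+M)^5}{(1-\alpha)^2}.$$
Let $\varepsilon\to0$ and apply Lemmas 1 and 5.

### The best constant for $\mu\ge0$

Here we use the gradient of a convex function, a device that Kovalev and Maldonado [KM] applied to Riesz potentials. We may assume $0<\alpha<1$. Primes now denote $\partial_s$ at fixed $x$. Put
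$$w_t=e^{u_t},\qquad a=\int\frac{d\mu(y)}{1+|\eta_y|^2},\qquad G=X\otimes X+2\int\Psi(\eta_y)\otimes\Psi(\eta_y)\,d\mu(y).$$
The matrix $G$ is positive semidefinite. By (13),
$$w_t'=-aw_t,\qquad -t^2D^2w_t=-w_t'\,I-w_tG.$$
We have $a'=2\int|\Psi(\eta_y)|^2d\mu(y)$, and Cauchy–Schwarz gives $|X|^2\le a(\alpha-a)$. Consequently
$$w_t\operatorname{tr}G\le w_t\big(a'+a(\alpha-a)\big)=-\big((\alpha-a)w_t\big)'. \tag{18}$$

As $s\to\infty$, $a\to\alpha>0$ locally uniformly in $x$. So $w_t$ and $t^2D^2w_t$ decay exponentially in $s$, locally uniformly in $x$. Therefore
$$F(x)=-\int_{\log\varepsilon}^\infty t^2\big(\nabla w_t(x)-\nabla w_t(0)\big)\,ds$$
is a $C^1$ map with $DF=w_\varepsilon I-\int_{\log\varepsilon}^\infty w_tG\,ds$. By (18),
$$(1-\alpha)\,w_\varepsilon I\le DF\le w_\varepsilon I$$
as symmetric matrices.

In particular $F$ is an injective local diffeomorphism. Since $w_\varepsilon(x)\ge c(1+|x|)^{-\alpha}$ for some $c>0$, we have $F(x)\cdot x/|x|\to\infty$ as $|x|\to\infty$. So $F$ is proper, and hence onto. The map $(1-\alpha)^{-1/2}F$ shows that $e^{u_\varepsilon}$ is $(1-\alpha)^{-1/2}$-realizable. By Lemmas 1 and 5, so is $e^u$.

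For optimality, take $e^u=|x|^{-\alpha}$ and let $f$ satisfy (3). The sphere $\partial B_1$ has $g$-area $n\omega_n$ and $g$-distance $1/(1-\alpha)$ from the origin. Its image has area at most $L^{n-1}n\omega_n$ and encloses a ball of radius $1/(L(1-\alpha))$. Nearest-point projection onto that ball does not increase area. Hence $L\ge1/(L(1-\alpha))$, that is, $L\ge(1-\alpha)^{-1/2}$. By Lemmas 1 and 5, no smaller constant works for all smooth normal metrics with $\mu\ge0$ and this $\alpha$ either. $\blacksquare$

### Theorem C

**(a) ⇒ (b).** Let $a_0=\max_y\mu^+(\{y\})$, which is less than $1$. Choose $\delta>0$ with $\max\{a_0,\mu(\mathbb R^n)\}<1-2\delta$; in particular $\delta<\frac12$.

Since $\mu^+$ is finite, $\sup_x\mu^+(\overline B(x,r))\to a_0$ as $r\to0$. So there is $r_0>0$ such that every closed ball of radius at most $r_0$ has $\mu$-mass at most $1-\delta$. Choose $R$ with $|\mu|(\mathbb R^n\setminus B_R)<\delta$. A ball that contains $B_R$, or is disjoint from it, also has $\mu$-mass at most $1-\delta$.

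Thus $\mu(\overline B(x_0,t))>1-\delta$ forces $t>r_0$ and $\big|t-|x_0|\big|\le R$. These values of $t$ have $dt/t$-measure at most $2R/r_0$. Proposition 6 applies with $\ell=2R/r_0$, and Lemmas 1 and 5 give (3) for some $L$. Taking determinants gives (b).

**(b) ⇒ (c).** By Gehring's theorem [Ge], the Jacobian of a quasiconformal homeomorphism of $\mathbb R^n$ is an $A_\infty$ weight.

**(c) ⇒ (a).** Fix $y$, and let $\bar u(r)$ be the average of $u$ over $B(y,r)$. We use two standard properties of an $A_\infty$ weight [St, Chapter V]. Its arithmetic and geometric means on balls are comparable, so
$$V_g(B(y,r))\asymp r^ne^{n\bar u(r)}.$$
Also, there is $\kappa>0$ with $V_g(B(y,r))\le C\Lambda^{-n\kappa}V_g(B(y,\Lambda r))$ for all $r>0$ and $\Lambda>1$. Together these give
$$\log\Lambda+\bar u(\Lambda r)-\bar u(r)\ge\kappa\log\Lambda-C, \tag{19}$$
with $C$ independent of $r$ and $\Lambda$.

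On the other hand,
$$\bar u(\Lambda r)-\bar u(r)=-\int h_\Lambda\Big(\frac{z-y}r\Big)d\mu(z),\qquad h_\Lambda(\xi)=\frac1{\omega_n}\int_{B_1}\log\frac{|\Lambda x-\xi|}{|x-\xi|}\,dx .$$
The function $h_\Lambda$ is continuous, vanishes at infinity, and has $h_\Lambda(0)=\log\Lambda$. Letting $r\to0$ and $r\to\infty$ in (19) gives
$$(1-\gamma)\log\Lambda\ge\kappa\log\Lambda-C$$
for $\gamma=\mu(\{y\})$ and $\gamma=\mu(\mathbb R^n)$, respectively. Letting $\Lambda\to\infty$ gives $\gamma\le1-\kappa$ in both cases. $\blacksquare$
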